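\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Prop}{Proposition}[section]
\newtheorem*{Theorem}{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}

\title{On the de Rham--Betti classes of certain elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on an elliptic surface over $\QQ$ with sufficiently many additive fibres,
every de Rham--Betti class of degree two is algebraic. The result covers families of
non-isotrivial surfaces of arbitrarily large geometric genus.
\end{abstract}

\maketitle

Let $X$ be a smooth, projective variety over a number field $k \subset \CC$. A class in
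$H^2_{\dR}(X/k)$ is a \emph{de Rham--Betti class} if its integrals over all integral
two-cycles of $X(\CC)$ lie in $2\pi i \QQ$. Rational multiples of Chern classes of line bundles,
which we call algebraic classes, have this property. Grothendieck's period conjecture predicts that there
are no other examples (see \cite[7.5]{An2}, \cite{BC}). This is the counterpart in transcendence theory
of Lefschetz's theorem on $(1,1)$-classes.

We consider this prediction for a relatively minimal elliptic surface $\pi: X \to \PP^1$
with a section and with at least one singular fibre. Put $\chi = \chi(\OO_X) = p_g(X)+1$.
Call a geometric fibre, and the point below it, \emph{special} if its local monodromy has finite order $m>1$.
Writing $e$ for the Euler number, the special fibres are the following.
\begin{equation*}
\begin{array}{c|ccccccc}
 & II & III & IV & I_0^* & IV^* & III^* & II^* \\ \hline
 e & 2&3&4&6&8&9&10 \\
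 m & 6&4&3&2&3&4&6
\end{array}
\end{equation*}
Define $\delta = \chi - \sum 1/m$, the sum running over all special fibres. If the only
starred fibres are of type $I_0^*$, then $12\delta$ is the degree of the $j$-invariant.
Our hypothesis is
\begin{equation} \tag{$*$}
\begin{cases}
 \delta < 1 & \text{if $\chi$ is odd,} \\
 \delta < \frac{e}{6} - \frac{1}{m} \ \text{ for some special fibre} & \text{if $\chi$ is even.}
\end{cases}
\end{equation}
Combining normal functions with the method of Schneider and Lang, we obtain

\begin{Theorem}
a) Let $X$ be defined over a number field $k$ and satisfy $(*)$. If $\xi \in H^2_{\dR}(X/k)$
is a de Rham--Betti class for every embedding $k \hookrightarrow \CC$, then $\xi$ is algebraic.

b) Let $X$ be defined over $k \subset \CC$ and satisfy $(*)$. If $k$ is $\QQ$ or imaginary quadratic,
then all de Rham--Betti classes in $H^2_{\dR}(X/k)$ are algebraic.

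c) Let $f \in k[t]$ be squarefree. Condition $(*)$ holds for the surfaces
\begin{align*}
 f(t)\,y^2 &= x^3+tx+t, && \text{where } f(-27/4) \neq 0, \\
 f(t)\,y^2 &= x(x-1)(x-t), && \text{where } f(0)f(1) \neq 0, \ \deg f \equiv 1 \bmod 4.
\end{align*}
\end{Theorem}

By Poincar\'e duality, b) contains an irrationality statement: if $X$ is defined over $\QQ$ and
$Z \in H_2(X(\CC),\QQ)$ is not the class of an algebraic cycle, then
$\frac{1}{2\pi i}\int_Z \omega$ is irrational for some $\omega \in H^2_{\dR}(X/\QQ)$.
The Theorem does not settle the general conjecture. We need $(*)$, and over number fields other
than those in b) we need all complex embeddings, whereas the conjecture asks for only one.

The conjecture in degree two is known for abelian varieties \cite{Bo}. Bost and Charles \cite{BC}
deduced it for products of curves, abelian varieties and K3 surfaces, and for hyperk\"ahler
varieties with $b_2 \geq 4$; see \cite{KSV} for further developments. These results rest on transcendence
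theorems for commutative algebraic groups, and they concern motives of abelian type. The theory of
$G$-functions excludes period relations of bounded degree in more general families, but at suitably
chosen members only \cite{An1}, \cite{BBU}. Our result applies to every member of the families in c),
and it uses no relation between $H^2(X)$ and the cohomology of an abelian variety. Indeed, for large $\deg f$
these families have big orthogonal monodromy \cite{Ka} and $p_g \geq 2$, which rules out such a relation
for the very general member (cf.\ \cite[\S 7]{De}).

The proposal to approach the conjecture through Jacobian fibrations and theorems of
Schneider--Lang type is due to Bost \cite{Bo}. The differential equation which we use goes back to
Manin \cite{Ma}. The additional ingredients here are that each special fibre provides an algebraic
initial value for this equation, and that the solution can be chosen with few essential singularities.
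The concluding transcendence argument follows the usual pattern (\cite{La}; see \cite{Ga}, \cite{He} for
affine curves). We give it in full, because the exact constant matters.

\vspace{2ex}

Section \ref{Weierstrass} contains two estimates for Weierstrass functions. In Section \ref{Normal}
we attach a transcendental function to a non-algebraic de Rham--Betti class. Section \ref{Proof} shows
that under $(*)$ no such function exists.

\section{Weierstrass functions} \label{Weierstrass}

Let $\wp(z;g_2,g_3)$ and $\sigma(z;g_2,g_3)$ be the Weierstrass functions of the curve
$y^2=4x^3-g_2x-g_3$. It is classical that $\sigma$ is an entire function of all three variables.
Hence so are
\begin{equation*}
 A := \sigma^2, \qquad B := \sigma^2 \wp = (\sigma')^2 - \sigma \sigma''.
\end{equation*}
They have no common zero where $g_2^3 \neq 27g_3^2$, and they are homogeneous:
\begin{equation} \label{Homog}
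\begin{aligned}
 A(z;\lambda^4g_2,\lambda^6g_3) &= \lambda^{-2} A(\lambda z;g_2,g_3), \\
 B(z;\lambda^4g_2,\lambda^6g_3) &= B(\lambda z;g_2,g_3).
\end{aligned}
\end{equation}

\begin{Prop} \label{OrderTwo}
If $(g_2,g_3)$ ranges over a bounded subset of $\CC^2$, there is a constant $C$ with
$|A|, |B| \leq \exp \big( C(1+|z|^2) \big)$ for all $z \in \CC$.
\end{Prop}

\begin{proof}
The duplication formulas for $\sigma$ and $\wp$ read
\begin{equation*}
 A(2z) = 4AB^3-g_2A^3B-g_3A^4, \qquad B(2z) = \big(B^2+\tfrac{1}{4}g_2A^2\big)^2+2g_3A^3B,
\end{equation*}
with the right hand sides evaluated at $z$. So the supremum $K(R)$ of $\max(1,|A|,|B|)$ over $|z| \leq R$ and
over the given set satisfies $cK(2R) \leq (cK(R))^4$ for some $c \geq 1$. Thus $\log K(2^n) = O(4^n)$.
\end{proof}

Let now $k$ be a number field with ring of integers $\OO_k$. Following Hurwitz \cite{Hu}, consider the set
$\HH \subset k[[u]]$ of all series $h$ with $h^{(n)}(0) \in \OO_k$ for every $n \geq 0$. By the Leibniz rule
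this is a ring, and it contains $\OO_k[[u]]$. If $h \in \HH$ and $h(0)=0$, then $h^n/n! \in \HH$ for all $n$.
This follows by induction from $(h^n/n!)' = h' \cdot h^{n-1}/(n-1)!$.

\begin{Prop} \label{Denominators}
Let $G_2,G_3 \in k[u]$. Assume that $V=(V_1,V_2) \in k[[u]]^2$ satisfies $V(0)=0$ and
$V' = MV+\beta$, where the entries of the matrix $M$ and of the vector $\beta$ lie in $k(u)$ and
have no pole at $0$. Put
\begin{equation*}
 W := 1/\wp(V_1;G_2,G_3) \in V_1^2 \, k[[u]].
\end{equation*}
Then $W(Nu) \in \HH$ for all sufficiently divisible integers $N$.
\end{Prop}

\begin{proof}
As a function of $z$, the series $w = 1/\wp$ satisfies
\begin{equation*}
 w'' = 2 - \tfrac{3}{2} g_2w^2 - 2g_3w^3, \qquad w(0)=w'(0)=0.
\end{equation*}
Therefore $w = \sum_{n \geq 2} P_n(g_2/2,g_3) \, z^n/n!$ for polynomials $P_n$ with integer coefficients.
Choose an integer $N_0>0$ such that $N_0^4G_2/2$ and $N_0^6G_3$ lie in $\OO_k[u]$. By (\ref{Homog}),
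\begin{equation} \label{Expansion}
 W = N_0^2 \sum_{n \geq 2} P_n \big(N_0^4G_2/2, N_0^6G_3 \big) \frac{(V_1/N_0)^n}{n!}.
\end{equation}
For sufficiently divisible $N$, the entries of $NM(Nu)$ and of $N\beta(Nu)/N_0$ lie in $\OO_k[[u]]$.
These are the coefficients of the differential equation of $V(Nu)/N_0$. Differentiating that equation
repeatedly, we find $V(Nu)/N_0 \in \HH^2$. So each term of (\ref{Expansion}) lies in $\HH$ after
substituting $Nu$ for $u$.
\end{proof}

\section{Normal functions} \label{Normal}

Let $\pi: X \to \PP^1$ be an elliptic surface over a number field $k$ as in the introduction. Condition $(*)$
is not needed in this section. We use the standard theory of such surfaces \cite{Ko}, \cite{Mi}.
In particular, $X$ has first Betti number zero, and $\LL := R^1\pi_*\OO_X \simeq \OO(-\chi)$.

Let $\xi \in H^2_{\dR}(X/k)$ be a de Rham--Betti class for every embedding $\tau: k \hookrightarrow \CC$.
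\emph{We assume that its image $\xi^{0,2}$ in $H^2(X,\OO_X)$ is not zero.} Both properties persist under
finite extensions of $k$, and we make such extensions freely.

The intersection number of $\xi$ with any curve is rational, as one sees by applying one $\tau$.
The zero section and the components of the fibres span a non-degenerate sublattice of the
N\'eron--Severi group. After subtracting an algebraic class, which does not change $\xi^{0,2}$, we may
thus assume that $\xi$ is orthogonal to this sublattice. After multiplying by a positive integer,
$\tau\xi$ comes from $H^2(X_\tau,\ZZ(1))$ for each $\tau$, where $\ZZ(1)=2\pi i\ZZ$. This integral class
restricts to zero on every fibre, singular or not, because its degree on each component is zero.

\vspace{2ex}
Let $\Gamma \subset X \times \PP^1$ be the graph of $\pi$ and let $p$ be the projection to $\PP^1$.
The sheaf $\GG := R^2p_*\OO(-\Gamma)$ sits in an exact sequence
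\begin{equation} \label{Coherent}
 0 \to \LL \to \GG \to H^2(X,\OO_X) \otimes \OO_{\PP^1} \to 0.
\end{equation}
Since $\OO(-\Gamma) = \pi^*\OO(-1) \boxtimes \OO(-1)$, the sheaf $\GG$ is a sum of copies of $\OO(-1)$.
In particular $H^0(\PP^1,\GG)=0$. The preimage $\EE \subset \GG$ of $\xi^{0,2} \otimes \OO_{\PP^1}$ is an extension
\begin{equation} \label{DefE}
 0 \to \LL \to \EE \to \OO_{\PP^1} \to 0.
\end{equation}
\emph{We fix an effective divisor $D$ on $\PP^1$ and a section $\alpha \in H^0(\PP^1,\EE(D))$ which maps to
$\xi^{0,2}$.} They will be specified in Section \ref{Proof}. As $\GG$ has no global sections, $\alpha$ has
at least one pole.

We may assume that the points of $D$ and the special points are $k$-rational. Choose a coordinate $t$ with
$\infty \in D$, and a minimal equation
\begin{equation*}
 y^2 = 4x^3 - g_2(t)x - g_3(t), \qquad g_2,g_3 \in k[t].
\end{equation*}
The form $\omega = dx/y$ generates $\LL^\vee$ over the affine line. At $\infty$ the minimal equation has
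coefficients $t^{-4\chi}g_2$ and $t^{-6\chi}g_3$, its $x$-coordinate is $t^{-2\chi}x$, and its differential is $t^\chi\omega$.

\vspace{2ex}
Fix an embedding $\tau$ and pass to the analytic category. Let $\iota$ be the inclusion of the complement of
$\Gamma$. The morphism $\iota_!\ZZ(1) \to \OO(-\Gamma)$ maps the exact sequence
\begin{equation*}
 0 \to R^1\pi_*\ZZ(1) \to R^2p_*\iota_!\ZZ(1) \to H^2(X_\tau,\ZZ(1)) \to R^2\pi_*\ZZ(1)
\end{equation*}
to (\ref{Coherent}). By our normalization, $\tau\xi$ lifts near \emph{every} point of $\PP^1(\CC)$ to a section
$\gamma$ of $R^2p_*\iota_!\ZZ(1)$. Let $\bar\gamma$ be the image of $\gamma$ in $\GG$. Then
$\alpha - \bar\gamma$ is a local holomorphic section of $\LL(D)$, and we put
\begin{equation*}
 z := \langle \alpha - \bar\gamma, \omega \rangle.
\end{equation*}
On a smooth fibre the pairing is $\pm\frac{1}{2\pi i}$ times the integral of the cup product. So another choice
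of $\gamma$ changes $z$ by a period of $\omega$. It follows that
\begin{equation*}
 x_\tau(t) := \wp \big( z(t);g_2(t),g_3(t) \big)
\end{equation*}
is a well-defined holomorphic map from $Y_\tau := \PP^1(\CC) \setminus \tau(D)$ to $\PP^1(\CC)$. It extends
over the points of $Y_\tau$ with singular fibre, because $\wp=B/A$ with $A,B$ entire.

\begin{Prop} \label{Transcendental}
The map $x_\tau$ is not identically $\infty$, and it is transcendental over $\CC(t)$.
\end{Prop}

\begin{proof}
Assume the contrary. A meromorphic function on $Y_\tau$ which is algebraic over $\CC(t)$ is rational.
Hence $(\wp(z),\wp'(z))$ is an algebraic section $P$ of $\pi$, possibly the zero section.

Let $d$ be a pole of $\alpha$, and use the minimal equation at $d$. Then $z$ has a pole at $d$.
Some multiple $nP$ with $n>0$ meets the identity component of the fibre over $d$. The exponential map from
$\LL$ to the identity component of the N\'eron model is a surjective local isomorphism. So $nP$ has a
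holomorphic logarithm $z_0$ near $d$. On a punctured disc around $d$, the function $nz-z_0$ is a
single-valued period of $\omega$. By the local invariant cycle theorem, it comes from a section of $R^1\pi_*\QQ(1)$
over the whole disc. It is therefore holomorphic at $d$, a contradiction.
\end{proof}

For a point $d$ of $D$ of multiplicity $n_d$, let $s_d$ be the local coordinate $t-d$, or $1/t$ if $d=\infty$.
Put
\begin{equation} \label{Rho}
 \rho_d := \begin{cases} 2n_d - e_d/6 & \text{if $d$ is special, with Euler number $e_d$,} \\
 2n_d & \text{otherwise.} \end{cases}
\end{equation}
Note that $\rho_d>0$.

At a special point with local coordinate $s$, the minimal discriminant has order $e$ and the $j$-invariant
has no pole. Write $s=u^m$ and $b = em/12$, an integer between $1$ and $5$. Then
\begin{equation} \label{GoodModel}
 G_2 := u^{-4b}g_2, \qquad G_3 := u^{-6b}g_3
\end{equation}
are polynomials in $u$ which define a smooth elliptic curve at $u=0$.

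\begin{Prop} \label{Growth}
There are holomorphic functions $A_\tau,B_\tau$ on $Y_\tau$ without common zero such that $x_\tau=B_\tau/A_\tau$ and
\begin{equation*}
 |A_\tau|, |B_\tau| \leq \exp \big( C |s_d|^{-\rho_d} \big) \quad \text{near each point $d$ of $D$.}
\end{equation*}
\end{Prop}

\begin{proof}
Near $d$, use the minimal equation at $d$ and one choice of $\gamma$. Then $z = O(|s_d|^{-n_d})$. On a small punctured
disc, $A(z;g_2,g_3)$ and $B(z;g_2,g_3)$ are holomorphic and have no common zero. They satisfy the required bound by
Proposition \ref{OrderTwo}. If $d$ is special, apply that proposition to $(u^bz;G_2,G_3)$ and use
(\ref{Homog}); powers of $s_d$ are absorbed by the exponential. The quotient of the two functions is $x_\tau$,
provided that for $d=\infty$ we multiply $B$ by $t^{2\chi}$.

The line bundle $x_\tau^*\OO(1)$ on $Y_\tau$ has two generating sections with quotient $x_\tau$. Identifying them with
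the local pairs above trivializes it on the punctured discs. This extends it to a holomorphic line bundle on
$\PP^1(\CC)$. The extension has a meromorphic section without zeros or poles outside $\infty$. Dividing the two generating
sections by it, we get $A_\tau$ and $B_\tau$. Near $d$ they differ from the local pair by a factor which is meromorphic at $d$.
\end{proof}

So far we have only used that $\xi^{0,2}$ is defined over $k$. The full de Rham class enters now.

\begin{Prop} \label{Arithmetic}
Let $t_0$ be a special point outside $D$, and write $t=t_0+u^m$. There is a series $w \in k[[u]]$ such that, for every
$\tau$, the series $\tau w$ is the expansion of $1/x_\tau$ at $\tau(t_0)$. Moreover, there is an integer $N>0$ with the
following property. If $h,j,n \geq 0$ and $c$ is the coefficient of $u^n$ in $t^hw^j$, then
\begin{equation*}
 N^{n+h+j}\,(n+10j)! \; c \in \OO_k.
\end{equation*}
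\end{Prop}

\begin{proof}
Over the open set where $\pi$ is smooth, the de Rham cohomology of the pairs $(X,X_t)$ gives an exact sequence
\begin{equation*}
 0 \to H^1_{\dR}(X_t) \to H^2_{\dR}(X,X_t) \to H^2_{\dR}(X) \to H^2_{\dR}(X_t)
\end{equation*}
of vector bundles with Gauss--Manin connection $\nabla$, defined over $k$. Projecting the de Rham complexes to their
terms of degree zero maps this sequence to (\ref{Coherent}). Since $\xi$ vanishes on the fibres and
$H^1_{\dR}(X_t) \to \LL$ is surjective, there is a rational section $\widetilde\alpha$ of $H^2_{\dR}(X,X_t)$ over $k$
which lifts both $\xi$ and $\alpha$. As $\xi$ is constant, $\nabla\widetilde\alpha$ has values in $H^1_{\dR}(X_t)$.

Fix $\tau$ and choose $\gamma$ on a disc around $t_0$. On the punctured disc, $\gamma$ is a horizontal section of
$H^2_{\dR}(X,X_t)$. Hence $v := \widetilde\alpha-\gamma$ is a single-valued section of $H^1_{\dR}(X_t)$ with
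$\nabla v = \nabla\widetilde\alpha$. Its coordinates $z = \langle v,\omega \rangle$ and
$\zeta := \langle v,x\omega \rangle$ therefore satisfy a system
\begin{equation} \label{Manin}
 \frac{d}{dt}\binom{z}{\zeta} = M_0 \binom{z}{\zeta} + \beta_0,
\end{equation}
where $M_0$ and $\beta_0$ have entries in $k(t)$ and do not depend on $\tau$.

For the equation (\ref{GoodModel}), the forms $\omega$ and $x\omega$ are replaced by $u^b\omega$ and $u^{-b}x\omega$.
So $U := (u^bz,u^{-b}\zeta)$ satisfies $dU/du = MU+\beta_1$ with coefficients in $k(u)$, and $M$ has no pole at $u=0$
because the fibre there is smooth. If $\Phi$ is a fundamental matrix of the homogeneous system near $u=0$, then
$\Phi^{-1}U$ is single-valued and has the meromorphic derivative $\Phi^{-1}\beta_1$. Thus $z$ and $\zeta$ are
meromorphic at $t_0$.

We claim that $(z,\zeta)$ is the only solution of (\ref{Manin}) in $\CC((t-t_0))^2$. The difference of two solutions
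converges, since $M$ is regular. So it gives a vector in $H^1(X_t,\CC)$ which is invariant under the local monodromy. But an
element of $\mathrm{SL}_2(\ZZ)$ of finite order $m>1$ has no eigenvalue $1$. This proves the claim.
The solution is then fixed by $\mathrm{Aut}(\CC/\tau k)$, so it comes from a solution in $k((t-t_0))^2$. By uniqueness
again, this formal solution is the same for all $\tau$.

As $t_0 \notin D$, the function $z$ is holomorphic at $t_0$, and $u^bz$ vanishes at $u=0$. Let $V$ be obtained from $U$ by
deleting the finitely many terms of degree $\leq 0$. Then $V_1=u^bz$, and $\beta := V'-MV$ has entries in
$k(u) \cap k[[u]]$. So Proposition \ref{Denominators} applies. By (\ref{Homog}), the series
$w := u^{-2b}W \in k[[u]]$ is the expansion of $1/x_\tau$ for every $\tau$.

Finally, choose $N_1$ with $W(N_1u) \in \HH$ and $N_1t_0 \in \OO_k$. Then $N_1^ht^hW^j$ lies in $\HH$ after substituting
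$N_1u$ for $u$. Since $c$ is the coefficient of $u^{n+2bj}$ in $t^hW^j$, the number
$N_1^{h+n+2bj}(n+2bj)!\,c$ is integral. As $b \leq 5$, we may take $N=N_1^{10}$.
\end{proof}

\noindent \emph{Summary.} Let $t_1,\ldots,t_r$ be the special points outside $D$, with monodromy orders
$m_1,\ldots,m_r$, and write $t=t_i+u^{m_i}$ near $t_i$. We have obtained series $w_1,\ldots,w_r \in k[[u]]$ with the
following properties.

i) For every non-zero polynomial $P$ in two variables over $k$, we have $P(t,w_i) \neq 0$ for all $i$.
This follows from Proposition \ref{Transcendental}.

ii) For every $\tau$, the series $\tau w_i$ is the expansion of $A_\tau/B_\tau$ at $\tau(t_i)$, with $A_\tau,B_\tau$ as in
Proposition \ref{Growth}. In particular, $B_\tau$ does not vanish at $\tau(t_i)$.

iii) There are constants $N$ and $C$ such that the coefficient of $u^n$ in $t^hw_i^j$ becomes integral after
multiplication by $N^{n+h+j}(n+10j)!$, and all its conjugates have absolute value at most $C^{n+h+j}$.
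This follows from Proposition \ref{Arithmetic} and from Cauchy's inequalities.

\section{Proof of the Theorem} \label{Proof}

\noindent a) It suffices to prove $\xi^{0,2}=0$. Indeed, $\tau\xi$ is then a rational class of type $(1,1)$. By
Lefschetz's theorem a multiple of it is the class of a line bundle. The line bundle can be chosen over a finite extension
of $k$, and taking its norm shows that $\xi$ is algebraic.

So assume $\xi^{0,2} \neq 0$. Then $\chi \geq 2$, and Section \ref{Normal} applies. The plan is to choose $D$ so small that
the zeros which we can impose at the special points outweigh the growth at $D$.

\vspace{1ex}
1) \emph{The divisor $D$.} Put $a = \lfloor \chi/2 \rfloor$. The bundle $\EE(a)$ has rank $2$ and degree $2a-\chi$.
By Riemann--Roch, $h^0(\EE(a)) \geq 1$ if $\chi$ is odd and $h^0(\EE(a)) \geq 2$ if $\chi$ is even.
Since $H^0(\LL(a))=0$, the map $H^0(\EE(a)) \to H^0(\OO(a))$ induced by (\ref{DefE}) is injective.
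Choose a non-zero section of $\EE(a)$, with image $Q$. If $\chi$ is even, choose it such that $Q$ vanishes at the special
point occurring in $(*)$. Let $D$ be the divisor of $Q$, and let $\alpha$ be the chosen section divided by $Q$.

With the notation of the summary and of (\ref{Rho}), put
\begin{equation*}
 \mu := \sum_{i=1}^r \frac{1}{m_i}, \qquad \rho := \sum_{d \in D} \rho_d > 0.
\end{equation*}
Since $D$ has degree $a$, we get
\begin{equation*}
 \mu - \rho = \chi - 2a - \delta + \sum_{d \in D \text{ special}} \Big( \frac{e_d}{6} - \frac{1}{m_d} \Big).
\end{equation*}
All terms of the last sum are positive. Hence $(*)$ gives $\mu > \rho$ for either parity of $\chi$.
In particular $r \geq 1$.

\vspace{1ex}
2) \emph{The auxiliary polynomial.} Let $\kappa=[k:\QQ]$, let $q \geq 2r\kappa$ be an integer and let $T$ be a large
multiple of $q$. Below, $c_1$ and $c_2$ depend neither on $q$ nor on $T$. The constants implied by $O(\cdot)$ may depend
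on $q$, but not on $T$. We look for a non-zero polynomial
\begin{equation*}
 P(t,w) = \sum_{h=0}^{T/q} \, \sum_{j=0}^{q^2} p_{hj} \, t^hw^j, \qquad p_{hj} \in \ZZ,
\end{equation*}
such that $F_i := P(t,w_i) \in k[[u]]$ is divisible by $u^T$ for $i=1,\ldots,r$.

Clear denominators by iii) and expand in an integral basis of $k$. The conditions become $R=r\kappa T$ linear
equations with integer coefficients of absolute value at most $H=\exp(T\log T+O(T))$. The number $R'$ of unknowns
satisfies $qT \leq R' = O(T)$. Siegel's lemma says that for $R'>R$ such a system has a non-zero integral solution bounded by
$(R'H)^{R/(R'-R)}$. So we can choose $P$ with
\begin{equation} \label{Height}
 \log \max |p_{hj}| \leq \frac{c_1}{q} \, T \log T + O(T).
\end{equation}

\vspace{1ex}
3) \emph{The lower bound.} By i), no $F_i$ is zero. Let $S \geq T$ be the smallest of their orders in $u$. After renumbering,
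\begin{equation*}
 F_1 = \theta u^S + \ldots, \qquad \theta \in k^*.
\end{equation*}
By iii), the number $N^{S+T/q+q^2}(S+10q^2)!\,\theta$ is a non-zero algebraic integer. Its norm has absolute value at least
$1$. Therefore some embedding $\tau$ satisfies
\begin{equation} \label{Lower}
 \log|\tau\theta| \geq -S\log S - O(S).
\end{equation}

\vspace{1ex}
4) \emph{The upper bound.} Use this $\tau$ to regard $k$ as a subfield of $\CC$. There are only finitely many embeddings,
so the constants below can be chosen independently of $\tau$. The function
\begin{equation*}
 F := \sum_{h,j} p_{hj} \, t^h A_\tau^j B_\tau^{q^2-j}
\end{equation*}
is holomorphic on $Y_\tau \subset \CC$. By ii), its expansion at $t_i$ is $B_\tau^{q^2}F_i$. So its order in $t-t_i$ is at least
$S/m_i$, with equality for $i=1$. Put
\begin{equation*}
 \varphi(t) := \sum_{i=1}^r \frac{1}{m_i}\log|t-t_i| - \frac{\mu}{\rho} \sum_{d \in D, \, d \neq \infty} \rho_d \log|t-d|.
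\end{equation*}
Then $\psi := \log|F| - S\varphi$ extends to a subharmonic function on $Y_\tau$. Since $B_\tau(t_1) \neq 0$, we have
\begin{equation*}
 \psi(t_1) = \log|\tau\theta| + O(S).
\end{equation*}
Near every point $d$ of $D$, including $\infty$, we have
\begin{equation*}
 \varphi = \frac{\mu}{\rho} \log \big( |s_d|^{-\rho_d} \big) + O(1).
\end{equation*}

For large $T$, the discs $|s_d| \leq S^{-1/\rho_d}$ are disjoint and contain none of the $t_i$. On their boundaries,
$\varphi = \frac{\mu}{\rho}\log S+O(1)$ and $\log|t| \leq \frac{1}{\rho_\infty}\log S+O(1)$. By Proposition \ref{Growth}, also
$|A_\tau|,|B_\tau| \leq \exp(CS)$ there. Together with (\ref{Height}) and $T \leq S$, this gives
\begin{equation*}
 \log|F| \leq \frac{c_2}{q} \, S\log S + O(S)
\end{equation*}
on these circles. The maximum principle for $\psi$ on the complement of the discs yields
\begin{equation} \label{Upper}
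 \log|\tau\theta| \leq -\Big( \frac{\mu}{\rho} - \frac{c_2}{q} \Big) S\log S + O(S).
\end{equation}

By 1), we can fix $q$ with $\mu/\rho - c_2/q > 1$. Then (\ref{Lower}) and (\ref{Upper}) contradict each other for large $T$.
Hence $\xi^{0,2}=0$, and a) follows.

\vspace{2ex}
\noindent b) Let $\tau$ be the given embedding of $k$. The only other possible embedding is $\bar\tau$. Complex conjugation
induces a homeomorphism $X_\tau(\CC) \to X_{\bar\tau}(\CC)$, under which the periods of $\bar\tau\xi$ are the complex
conjugates of those of $\tau\xi$. Since $2\pi i\QQ$ is stable under conjugation, a) applies.

\vspace{2ex}
\noindent c) The Euler numbers of the singular fibres add up to $12\chi$. So a fibre $I_n$ contributes $n/12$ to $\delta$,
and a special fibre contributes $e/12-1/m$. The latter is $0$ for $II$, $III$ and $I_0^*$, it is $1/3$ for $IV^*$, and it is $1/2$
for $III^*$.

A surface in the first family has a fibre $I_1$ at $t=-27/4$, a fibre $II$ or $IV^*$ at $0$, and a fibre $III$ or $III^*$ at
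$\infty$. Its other singular fibres are of type $I_0^*$. Hence $\delta \leq \frac{1}{12}+\frac{1}{3}+\frac{1}{2} < 1$, which
settles the case of odd $\chi$. Let $\chi$ be even. If $IV^*$ or $III^*$ occurs, this fibre has $e/6-1/m \geq 1 > \delta$.
Otherwise $\delta=1/12$, and the fibre $III$ has $e/6-1/m = 1/4$.

A surface in the second family has fibres $I_2$ at $0$, $1$ and $\infty$, because $\deg f$ is odd, and fibres $I_0^*$ at the
zeros of $f$. Hence $\delta=1/2$, and $\chi=(\deg f+1)/2$ is odd. \qed

\end{document}
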